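# The discrete slicing constant is linear in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the best constant $d_n$ in Koldobsky's discrete slicing problem satisfies $n/(2e)\le d_n\le 2n/(\pi e)+O(\log n)$. The previous upper bound was nearly cubic. The result follows from an asymptotically sharp inequality involving the polar body. We also determine the optimal order in every codimension, in the volume-free slicing problem, and in the flatness theorem for zonotopes.

## 1. Introduction

Write $G(K)=|K\cap\mathbb Z^n|$. A convex body $K$ is *symmetric* if $K=-K$, *centered* if its centroid is $0$, and *spanning* if $K\cap\mathbb Z^n$ spans $\mathbb R^n$. Its support function is $h_K$ and its polar is $K^\circ$. Its *lattice width* is the minimum of $h_K(y)+h_K(-y)$ over $y\in\mathbb Z^n\setminus\{0\}$. It is *hollow* if its interior contains no lattice point. Throughout, $n\ge2$, and $c,C$ denote positive absolute constants.

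In 2013 Koldobsky asked for the least $d_n$ such that every symmetric spanning body $K\subset\mathbb R^n$ has a linear hyperplane $H$ with
$$G(K)\le d_n\,\operatorname{vol}(K)^{1/n}\,G(K\cap H).$$

### Previous results

- Alexander, Henk and Zvavitch [1] proved $cn\le d_n\le C^n$. In codimension $k$ they obtained the constant $C^nn^k$, and $(Cn)^k$ for unconditional bodies.
- Regev [14] obtained a linear bound when $\operatorname{vol}(K)\le C^{n^2}$, and left the general case open.
- Freyer and Henk [6] proved $d_n\le Cn^2\omega(n)/\log n$ and suggested that the right order is linear. Here $\omega(n)$ is the supremum of the lattice widths of hollow bodies. With the bound $\omega(n)\le Cn\sqrt{\log n}$ of Letwin, Reis and Rothvoss [11], this gives $d_n\le Cn^3/\sqrt{\log n}$.

### New results

**Theorem 1.** Every symmetric spanning body $K$ has a linear hyperplane $H$ with
$$G(K)\le\Big(2+\frac{C\log n}{n}\Big)\operatorname{vol}(K^\circ)^{-1/n}\,G(K\cap H).\tag{1}$$
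The constant $2$ is optimal. Moreover,
$$\frac n{2e}\le d_n\le\frac{2n}{\pi e}+O(\log n).$$

The symmetric Mahler inequality $\operatorname{vol}(K)\operatorname{vol}(K^\circ)\ge4^n/n!$ was recently announced in [13]. Granting it, (1) gives
$$d_n=\frac n{2e}+O(\log n),$$
so the cross-polytope is asymptotically extremal. None of our numbered theorems uses [13].

**Theorem 2.** Let $K$ be centered and spanning, and let $1\le k<n$. There is a linear subspace $H$ of codimension $k$ with
$$G(K)\le(Cn)^k\operatorname{vol}(K)^{k/n}\,G(K\cap H).$$
For every $k$, this is optimal up to the value of $C$.

Next, let $s_n$ be the least constant such that every convex body has an affine hyperplane $A$ with $G(K)^{(n-1)/n}\le s_nG(K\cap A)$. The known bounds were $c\sqrt n\le s_n\le Cn\sqrt{\log n}$ [5, 6, 11], with the upper bound $Cn$ for symmetric bodies [5].

**Theorem 3.** We have $cn\le s_n\le9n$. For all large $n$, the lower bound is witnessed by a symmetric lattice polytope with $2n^3+1$ lattice points, at most $Cn^2$ of which lie in any affine hyperplane.

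Finally, Beck and Everett [2] showed that hollow zonotopes can have lattice width $cn$, and asked for the true order of the maximum. The bound of [11] gives $Cn\sqrt{\log n}$.

**Theorem 4.** In every dimension $n\ge1$, a hollow zonoid has lattice width at most $n$.

### Method

Bezdek and Litvak [3] turn volume inequalities into statements about lattice points on flats. They inscribe a hollow symmetric body in $K$ and apply the flatness theorem to it. In Section 3 we take a similar step, inscribing a zonotope built from the lattice points of $K$. In Section 5, flatness transfers volume estimates for sections to lattice point counts, as it also does in [6]. The sharp constant comes from a new coupling (Section 4), which develops Regev's idea of choosing the normal vector at random.

We use Minkowski's two theorems, the theorems of John and Brunn, and the following results.

- **Volume products.** For symmetric $K$, $\ \pi^n/n!\le\operatorname{vol}(K)\operatorname{vol}(K^\circ)\le(C/n)^n$ (Kuperberg [10]; Blaschke–Santaló).
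- **Rogers–Shephard.** $\operatorname{vol}(K-K)\le4^n\operatorname{vol}(K)$.
- **Centered bodies.** If $K$ is centered, then $-K\subset nK$. A section of codimension $k$ has at most $e^k$ times the volume of the parallel section through $0$ (Fradelizi [4]).
- **Covariance.** If $K$ is centered and its uniform measure has covariance $\Sigma$, then $h_K(y)\le(n+1)\langle\Sigma y,y\rangle^{1/2}$ [7]. Also $(\det\Sigma)^{1/2n}\le C\operatorname{vol}(K)^{1/n}$ (Klartag–Lehec [8]).
- **Kober's inequality** [9]. If $a_0,\dots,a_m\ge0$ have geometric mean $\gamma$, then $m\sum a_j^2+(m+1)\gamma^2\ge(\sum a_j)^2$.

## 2. Flatness of zonoids

We prove Theorem 4. By approximation from inside, it suffices to treat zonotopes. After a linear map, the lattice is some $\Lambda$ and the hollow body is $z+2\pi Z$, where
$$Z=\sum_i c_i[-u_i,u_i],\qquad c_i>0,\quad |u_i|=1,\qquad\sum_i c_i\,u_i\otimes u_i=I.$$
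This is Lewis's position. For generators $a_i$, it is obtained by minimizing $\sum|Ta_i|$ over $\det T=1$ and rescaling. Taking traces gives $\sum c_i=n$, so $h_Z(y)\le\sqrt n\,|y|$.

Put $s_i=\langle u_i,y\rangle$ and $\Psi(y)=\sum c_i\big(2s_i\arctan s_i-\log(1+s_i^2)\big)$. Then
$$\nabla\Psi=\sum 2c_i(\arctan s_i)\,u_i,\qquad\nabla^2\Psi=\sum\frac{2c_i}{1+s_i^2}\,u_i\otimes u_i .$$
Hence $y\mapsto x=\nabla\Psi(y)$ is a diffeomorphism of $\mathbb R^n$ onto an open set $\Omega\subset\pi Z$. On $\Omega$, the Legendre transform
$$U(x)=\langle x,y\rangle-\Psi(y)=\sum c_i\log(1+s_i^2)$$
has compact sublevel sets. It satisfies $\nabla U=y$ and $\nabla^2U=(\nabla^2\Psi)^{-1}$.

Let $(e_j)$ be an orthonormal eigenbasis of $\nabla^2\Psi$. The $j$th eigenvalue is the average of the numbers $2/(1+s_i^2)$ with weights $c_i\langle u_i,e_j\rangle^2$. Applying Jensen's inequality to its reciprocal and summing over $j$ gives
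$$\Delta U\le\sum c_i\frac{1+s_i^2}{2}=\frac{n+|\nabla U|^2}{2}.$$
So $f=e^{-U/2}$ satisfies $-\Delta f\le(n/4)f$. The function $f_\varepsilon=(f-\varepsilon)_+$ is Lipschitz with compact support in $\Omega$, and
$$\int|\nabla f_\varepsilon|^2=-\int f_\varepsilon\,\Delta f\le\frac n4\int f^2 .$$

On the torus $\mathbb R^n/\Lambda$, put $F=\big(\sum_{v\in\Lambda}f_\varepsilon(\cdot+v)^2\big)^{1/2}$. Then $\int F^2=\int f_\varepsilon^2$, and Cauchy–Schwarz gives $\int|\nabla F|^2\le\int|\nabla f_\varepsilon|^2$.

Since $z+\Omega-\Omega$ misses $\Lambda$, the functions $F$ and $F(\cdot+z)$ have disjoint supports. Their difference has mean zero and the same Rayleigh quotient as $F$. Let $y_0$ be a shortest nonzero vector of the dual lattice $\Lambda^*$. Parseval's identity, followed by $\varepsilon\to0$, gives $4\pi^2|y_0|^2\le n/4$. The width of $2\pi Z$ in direction $y_0$ is therefore
$$4\pi h_Z(y_0)\le4\pi\sqrt n\,|y_0|\le n.\qquad\blacksquare$$

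## 3. The upper bound in Theorem 3

Let $N=G(K)$. We may assume that $K\cap\mathbb Z^n$ lies in no affine hyperplane. Let $X$ be uniform on this set, with mean $\mu$, and consider the zonotope
$$Z=\big\{\mu+\mathbb E[\varphi(X)(X-\mu)]:\ |\varphi|\le\tfrac12\big\}.$$
Its points have the form $\mathbb E[(1+\varphi(X)-\mathbb E\varphi(X))X]$. These are convex combinations of points of $K$, so $Z\subset K$. The width of $Z$ in direction $y$ is $\mathbb E|\langle X-\mu,y\rangle|$.

Put $q=\lfloor N^{1/n}\rfloor+1$. Since $q^n>N$, some coset of $q\mathbb Z^n$ in $\mathbb Z^n$ misses $K$, and hence misses $Z$. By Theorem 4 there is $y\in\mathbb Z^n\setminus\{0\}$ with $\mathbb E|\langle X-\mu,y\rangle|\le qn$.

Let $\alpha$ be the largest atom of the integer variable $\langle X,y\rangle$. Then
$$qn\ge\int_0^\infty\big(1-\alpha(2s+1)\big)_+\,ds=\frac{(1-\alpha)^2}{4\alpha}.$$
Hence $1/\alpha\le4qn+2\le9nN^{1/n}$. $\blacksquare$

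## 4. A sharp random choice of normal vector

**Lemma 5.** Let $L\ge1$, and let $f$ be a log-concave probability density supported in $[0,L]$ with $f(t)=f(L-t)$. Then, with $0/0=0$,
$$J:=\int_0^1\frac{\sum_{j\in\mathbb Z}f(t+j)^2}{\sum_{j\in\mathbb Z}f(t+j)}\,dt\ge\frac1L .$$

*Proof.* Write $L=m+\theta$ with $m\ge1$ an integer and $0\le\theta<1$. The set $(t+\mathbb Z)\cap[0,L]$ has $m+1$ points for $t\in(0,\theta)$ and $m$ points for $t\in(\theta,1)$. Let $A(t)$ and $\gamma(t)$ be the arithmetic and geometric means of $f$ on this set. The integrand $R(t)$ of $J$ satisfies $R(t)\ge A(t)$, which settles the case $\theta=0$.

Assume $\theta>0$. Let $a$ and $b$ be the averages of $A$ over $(0,\theta)$ and $(\theta,1)$ respectively. Since $\theta(m+1)a+(1-\theta)mb=1$, we have
$$\frac1L=b+\frac{m+1}{L}\,\theta(a-b),\qquad J\ge b+\theta(a-b).\tag{2}$$

We claim that $\gamma(t)\le b$ for $t\in(0,\theta)$. We may assume $\gamma(t)>0$. Put $g_j=\log f(t+j)$. For $t'\in(\theta,1)$ and $\tau=t'-t$, concavity gives
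$$m\log A(t')\ge\sum_{j=0}^{m-1}\log f(t'+j)\ge(m+1)\log\gamma(t)-\big(\tau g_0+(1-\tau)g_m\big).$$
The average over $t'$ of the last bracket is
$$\tfrac12(g_0+g_m)+(\theta/2-t)(g_0-g_m).$$
The first term is at most $\log\gamma(t)$, because $(g_j)$ is concave. The second is nonpositive, because $g_m=\log f(\theta-t)$ and $f$ is nondecreasing on $[0,\theta]$. So the average of $\log A(t')$ is at least $\log\gamma(t)$, and Jensen's inequality proves the claim.

For $t\in(0,\theta)$, Kober's inequality and $\gamma\le A$ give
$$mR(t)\ge(m+1)A(t)-\gamma(t)\ge(m+1)A(t)-b.$$
Using $R\ge A$ on $(\theta,1)$, we obtain
$$J\ge b+\frac{m+1}{m}\,\theta(a-b).\tag{3}$$
Since $1\le(m+1)/L\le(m+1)/m$, the number $1/L$ lies between the lower bounds for $J$ in (2) and (3). $\blacksquare$

**Proposition 6.** Let $D$ be symmetric and spanning, let $L\ge1$, and put $v=\operatorname{vol}(\tfrac L2D^\circ)$. For every nonempty $S\subset D\cap\mathbb Z^n$ and $1\le k<n$, some linear subspace $H$ of codimension $k$ satisfies
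$$\frac{|S\cap H|}{|S|}\ge\Big(\frac1L-\frac{(L+1)^{k-1}}{v}\Big)_+^k .$$

*Proof.* Choose $\xi$ uniformly in $B=\tfrac L2D^\circ$. Then choose $\xi'$ uniformly in $B\cap(\xi+\mathbb Z^n)$, and put $Y=\xi'-\xi\in\mathbb Z^n$. Conditionally on $\xi\bmod\mathbb Z^n$, the points $\xi,\xi'$ are independent and identically distributed.

Fix $x\in S\setminus\{0\}$. By Brunn's theorem, $u=\langle x,\xi\rangle+L/2$ has a density as in Lemma 5. Since $x$ is integral, $u\bmod1$ is a function of $\xi\bmod\mathbb Z^n$. Conditional Jensen therefore gives
$$\begin{aligned}\mathbb P(\langle x,Y\rangle=0)&=\mathbb E\sum_j\mathbb P\big(\lfloor u\rfloor=j\mid\xi\bmod\mathbb Z^n\big)^2\\&\ge\mathbb E\sum_j\mathbb P\big(\lfloor u\rfloor=j\mid u\bmod1\big)^2=J\ge\frac1L.\end{aligned}$$
The same bound is trivial for $x=0$.

Let $F$ be a subspace spanned by at most $k-1$ integer vectors, and put $q=\lfloor L\rfloor+1$. Nonzero integer vectors have $h_D\ge1$ because $D$ is spanning, while $h_D\le L$ on $B-B$. So the points of $B\cap(\xi+(F\cap\mathbb Z^n))$ are distinct modulo $q(F\cap\mathbb Z^n)$. Hence
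$$\mathbb P(Y\in F)\le q^{k-1}\,\mathbb E\frac1{|B\cap(\xi+\mathbb Z^n)|}\le\frac{(L+1)^{k-1}}v .$$
The last step holds because the expectation is $1/v$ times the measure of the image of $B$ in $\mathbb R^n/\mathbb Z^n$.

Expose independent copies $Y_1,\dots,Y_k$ one at a time. For each $x\in S$, they are linearly independent and all orthogonal to $x$ with probability at least $(1/L-(L+1)^{k-1}/v)_+^k$. Averaging over $x\in S$ finishes the proof. $\blacksquare$

## 5. Proofs of Theorems 1 and 2

Let $K$ be centered and spanning. Put
$$D=K-K,\qquad T=5n^4,\qquad\varepsilon=\frac1{2n+1}.$$
Let $r_k$ be the minimum of $G(K)/G(K\cap H)$ over linear subspaces $H$ of codimension $k$.

Let $H\neq\{0\}$ be a *lattice subspace*, that is, one spanned by integer vectors. A linear functional $y$ on $H$ is *integral* if it takes integer values on $H\cap\mathbb Z^n$. Put $\|y\|_H=\max_{D\cap H}y$, and let $\ell(H)$ be the least norm of a nonzero integral functional. We use two observations about a nonzero integral functional $y$ on $H$.

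**Covering.** The lattice points of $K$ in any translate of $H$ lie in at most $\|y\|_H+1$ translates of $\ker y$. Indeed, their differences lie in $D\cap H\cap\mathbb Z^n$.

**Lifting** (as in Lovász–Scarf basis reduction). If $\dim H\ge2$, there is a nonzero integral functional on $H$ of the form
$$y'+ty,\qquad\|y'\|_H=\ell(\ker y),\quad|t|\le\tfrac12.\tag{4}$$
To see this, take a shortest nonzero integral functional on $\ker y$. Extend it to $H$ once integrally, and once by Hahn–Banach to get $y'$. The extensions differ by a multiple of $y$. Subtract the nearest integer multiple of $y$ from the integral one.

The next lemma is a variant of a dichotomy in [6, Section 4].

**Lemma 7.** Let $H$ be a lattice subspace of codimension $k$ and dimension $d\ge1$, and let $A$ be an integer translate of $H$.

(a) If $\ell(H)\le T$, then $G(K\cap A)\le(T+1)G(K\cap H')$ for some linear subspace $H'$ of codimension $k$.

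(b) If $\ell(H)>T$, then
$$\frac{G(K\cap A)}{G(K\cap H)}\le e\,\frac{\operatorname{vol}_d\big(K\cap(1+\varepsilon)^{-1}A\big)}{\operatorname{vol}_d(K\cap H)}\le e^{k+1}.$$

*Proof.* (a) The lattice points of $K\cap A$ lie in at most $T+1$ flats of codimension $k+1$. Each such flat lies in a linear subspace of codimension $k$.

(b) Let $\Gamma=H\cap\mathbb Z^n$. By John's theorem, $D\cap H$ contains an ellipsoid whose width with respect to $\Gamma$ is at least $2T/\sqrt n$. By Theorem 4, every translate of $(n^2/T)(D\cap H)$ within $H$ meets $\Gamma$. So this set contains a measurable fundamental domain $\Pi$ of $\Gamma$. Since $D\subset(n+1)K$ and $n^2(n+1)/T\le\varepsilon$, we have $\pm\Pi\subset\varepsilon(K\cap H)$.

The sets $x+\Pi$ with $x\in K\cap A\cap\mathbb Z^n$ are disjoint and lie in $(1+\varepsilon)K\cap A$. The sets $x+\Pi$ with $x\in K\cap\Gamma$ cover $(1-\varepsilon)(K\cap H)$. Comparing volumes gives the first inequality, because $\big(\frac{1+\varepsilon}{1-\varepsilon}\big)^d=(1+1/n)^d\le e$. The second is Fradelizi's theorem. $\blacksquare$

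### Proof of Theorem 2

Put $W=2\operatorname{vol}(D^\circ)^{-1/n}$. The Kuperberg and Rogers–Shephard inequalities give $W\le3n\operatorname{vol}(K)^{1/n}$. It suffices to prove
$$r_k\le(CW)^k.\tag{5}$$

Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\mathbb Z^n$ in the norm $h_D$. Then $\lambda_1\ge1$, and Minkowski's second theorem gives $\lambda_1\cdots\lambda_j\le W^j$ for all $j$. In particular $W\ge1$.

Set $H_0=\mathbb R^n$ and $\ell_i=\ell(H_{i-1})$, and let $H_i$ be the kernel of an integral functional attaining $\ell_i$. Among $i$ independent integer vectors, at least one is not orthogonal to $H_{i-1}$. Hence $\ell_i\le\lambda_i$. By the covering observation, $K\cap\mathbb Z^n$ lies in at most
$$N_j:=\prod_{i\le j}(\ell_i+1)\le(2W)^j$$
translates of $H_j$. By (4), $\ell_k\le\ell_{k+1}+\ell_k/2$, so $\ell_k\le2\ell_{k+1}$.

If $\ell_{k+1}>T$, Lemma 7(b) gives $r_k\le e^{k+1}(2W)^k$. Otherwise Lemma 7(a) gives $r_k\le(T+1)N_k$, and there are three cases.

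1. Suppose $W\ge3T^2$. Then $r_k\le(T+1)(2T+1)(2W)^{k-1}\le(2W)^k$.
2. Suppose $W<3T^2$ and $(4W)^k>2^n$. Then $k>n/\log_2(12T^2)$, so $T+1\le C^k$ and (5) follows.
3. Suppose $(4W)^k\le2^n$. Apply Proposition 6 with $S=K\cap\mathbb Z^n$ and $L=2W$. Here $v=2^n$ and $(L+1)^{k-1}/v\le1/(4W)$, so $r_k\le(4W)^k$.

This proves (5).

For $K=\operatorname{conv}(\pm e_1,\dots,\pm e_n)$ we have $r_k\ge1$ and $\operatorname{vol}(K)^{1/n}\le2e/n$. So the constant in Theorem 2 must be at least $(n/2e)^k$. $\blacksquare$

### Proof of Theorem 1

Let $K$ be symmetric and put $L_0=2\operatorname{vol}(K^\circ)^{-1/n}=W/2$. The interior of $K^\circ$ contains no nonzero integer point, so $L_0\ge1$ by Minkowski's first theorem. We must show that $r_1\le(1+C\log n/n)L_0$. By (5), we may assume that $n$ is large.

**Case $L_0\le n^{10}$.** Apply Proposition 6 to the body $K$, with $k=1$ and $L=n^{11/n}L_0$. Then $v=n^{11}$, and
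$$\frac1{r_1}\ge\frac{n^{-11/n}}{L_0}-n^{-11}\ge\frac{n^{-11/n}-1/n}{L_0},$$
as required.

**Case $L_0>n^{10}$.** Let $\xi$ be uniform in $K$, and put $|y|_*=(\mathbb E\langle\xi,y\rangle^2)^{1/2}$. Choose $y\in\mathbb Z^n\setminus\{0\}$ minimizing this norm, and put $\sigma=|y|_*$ and $H=y^\perp$. Minkowski's first theorem, the Klartag–Lehec theorem and the Blaschke–Santaló inequality give
$$\sigma\le C\sqrt n\operatorname{vol}(K)^{1/n}\le CL_0/\sqrt n .$$

Suppose $\ell(H)\le T$. By (4) and minimality, $\sigma\le2|y'|_*\le h_D(y')\le T$. Hence $h_K(y)\le(n+1)T$. The covering observation and Lemma 7(a) give
$$r_1\le(T+1)\big(2(n+1)T+1\big)\le Cn^9.$$

Suppose $\ell(H)>T$. The density $g$ of $\langle\xi,y\rangle$ is even and nonincreasing on $[0,\infty)$. Chebyshev's inequality gives $g(0)\ge1/(6\sigma)$. By Lemma 7(b),
$$r_1\le e\sum_{j\in\mathbb Z}\frac{g(j/(1+\varepsilon))}{g(0)}\le e\Big(1+\frac2{g(0)}\Big)\le e(1+12\sigma).$$

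In both subcases $r_1\le L_0$ for large $n$. This proves (1).

Kuperberg's inequality and $(n!)^{1/n}=n/e+O(\log n)$ give the upper bound on $d_n$. The cross-polytope has $\operatorname{vol}(K^\circ)=2^n$, so the constant $2$ is optimal. As shown above, it also gives $d_n\ge n/(2e)$. $\blacksquare$

## 6. The lower bound in Theorem 3

Let $n$ be large. We work in an auxiliary lattice, which can be mapped linearly onto $\mathbb Z^n$ at the end. Two classical results supply absolute constants $a,\kappa\in(0,1)$.

- **Conway–Thompson** [12, Chapter II], after rescaling. There is a lattice $\Lambda$ with minimum distance at least $a\sqrt n$ whose dual has minimum distance at least $4\sqrt n$.
- **Kashin** [15]. There are two orthonormal bases, together forming $u_1,\dots,u_{2n}$, such that $\frac1{2n}\sum|\langle u_i,y\rangle|\ge\kappa|y|/\sqrt n$ for all $y$.

Put $\eta=(a/200)^2$, $\delta=a\eta/160$ and $Q=\zeta n\operatorname{conv}(\pm u_i)$, where $\zeta\in(0,1)$ is a small absolute constant. We will round random points of $Q$ to $\Lambda$ and take their symmetric convex hull.

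### Step 1. Positioning $Q$

We use Maurey's sampling argument. Each point of $Q$ is the mean of a random vertex, of norm $\zeta n$. It is therefore within $\delta\sqrt n$ of some average of $m=\lceil\zeta^2n/\delta^2\rceil$ vertices. There are at most $\binom{4n+m}{m}$ such averages. Fix $\zeta$ so small that they form a $\delta\sqrt n$-net $\mathcal N\subset Q$ with $|\mathcal N|\le(5/4)^n$.

After rotating the $u_i$, we may assume
$$\operatorname{dist}(Q,\Lambda\setminus\{0\})>a\sqrt n/100.\tag{6}$$
Indeed, if (6) fails, some $v\in\mathcal N$ is within $a\sqrt n/50$ of a nonzero lattice point. Then $|v|\ge a\sqrt n/2$, and that lattice point has norm at most $2|v|$. By packing, there are at most $(6|v|/(a\sqrt n))^n$ such lattice points. A random rotation brings $v$ this close to a given one with probability at most $(a\sqrt n/(50|v|))^{n-1}$. The total failure probability is at most $C\sqrt n\,(5/4)^n(6/50)^n<1$.

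### Step 2. A random point of $Q$

Let $V_1,V_2,\dots$ be independent and uniform among the vectors $\pm u_i$. Put
$$P=\frac{\zeta n}2\sum_{j\ge1}j^{-2}V_j\in Q,\qquad\varphi(\xi)=\mathbb Ee^{2\pi i\langle P,\xi\rangle}.$$
We claim that
$$|\varphi(\xi)|\le C\exp\big(-c(\sqrt n\,|\xi|)^{1/2}\big).\tag{7}$$

For $\xi\ne0$, the variable $w=\sqrt n\,|\langle V_1,\xi\rangle|/|\xi|$ has $\mathbb Ew^2=1$ and $\mathbb Ew\ge\kappa$. Thus $\mathbb E[w\,1_{w\le2/\kappa}]\ge\kappa/2$, and so $\mathbb E[w^21_{w\le2/\kappa}]\ge\kappa^2/4$. Since $1-\cos x\ge x^2/4$ on $[0,2]$,
$$0\le\mathbb E\cos(tw)\le1-\kappa^2t^2/16\qquad(0\le t\le\kappa).$$
Now $\varphi(\xi)=\prod_j\mathbb E\cos(sj^{-2}w)$ with $s=\pi\zeta\sqrt n\,|\xi|$. For $s\ge1$, at least $\sqrt s/2$ indices satisfy $sj^{-2}\in[\kappa/4,\kappa]$. This proves (7).

### Step 3. Gaussian rounding

Let $\rho(x)=e^{-\pi|x|^2}$, extended to discrete sets by summation. The following estimates are of the kind introduced by Banaszczyk. By packing, every $2\sqrt n$-separated set $\Gamma$ satisfies
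$$\rho\big(\{x\in\Gamma:|x|\ge\sqrt n\}\big)\le\sum_{j\ge1}(j+2)^ne^{-\pi j^2n}\le7^{-n}.\tag{8}$$
Poisson summation then gives
$$\big|t^n\det(\Lambda)\,\rho(t\Lambda-p)-1\big|\le7^{-n}\qquad(0<t\le2,\ p\in\mathbb R^n).\tag{9}$$

Given $P=p$, choose $X=x\in\Lambda$ with probability $\rho(x-p)/\rho(\Lambda-p)$, and put $R=X-P$. The bounds in the rest of this step hold conditionally on every value of $P$.

By (9), $\mathbb Ee^{\pi|R|^2/2}\le2\cdot2^{n/2}$ and $\mathbb Ee^{2\pi\langle R,v\rangle}\le2e^{\pi|v|^2}$. Hence
$$\mathbb P(|R|>\sqrt n)\le2\cdot3^{-n},\qquad\mathbb P(|\langle R,v\rangle|>t|v|)\le4e^{-\pi t^2}.\tag{10}$$
Also $\rho(2\Lambda)/\rho(\Lambda-p)\le2\cdot2^{-n}$. In particular, every atom of $X$ has mass at most $2\cdot2^{-n}$.

For $\eta\le|b|\le1/2$ and $v\in\mathbb R^n$, we claim
$$\mathbb P\big(|R|\le\sqrt n,\ \operatorname{dist}(v+bR,\Lambda)\le4\delta\sqrt n\big)\le2(2/3)^n.\tag{11}$$
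Each value $r$ of $R$ in this event is within $a\sqrt n/40$ of some $r'\in b^{-1}(\Lambda-v)$. The map $r\mapsto r'$ is injective, since $\Lambda$ is $a\sqrt n$-separated. Moreover $|r'|^2\le|r|^2+3n/40$, so $\rho(r)\le(4/3)^n\rho(r')$. Poisson summation and $|b|\le 1/2$ give
$$\rho\big(b^{-1}(\Lambda-v)\big)\le\rho(b^{-1}\Lambda)\le\rho(2\Lambda).$$
Dividing by $\rho(\Lambda-p)$ proves (11).

### Step 4. Every hyperplane has probability $O(1/n)$

The lattice points of any affine hyperplane lie in a set $\{\langle x,y\rangle=h\}$, with $y\in\Lambda^*$ primitive and $h\in\mathbb Z$. Put $\Delta(\theta)=\operatorname{dist}(\theta y,\Lambda^*)$. By (9), $\mathbb P(X=x)\le2\det(\Lambda)\,\mathbb E\rho(x-P)$. Fourier inversion on $\mathbb Z$, Poisson summation, (7) and (8) give
$$\begin{aligned}\mathbb P(\langle X,y\rangle=h)&\le2\int_0^1\sum_{z\in\Lambda^*}\rho(\theta y-z)\,|\varphi(\theta y-z)|\,d\theta\\&\le2\cdot7^{-n}+C\int_0^1\exp\big(-c(\sqrt n\,\Delta(\theta))^{1/2}\big)\,d\theta .\end{aligned}$$

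We now use Halász's sumset argument. For $0<r<\sqrt n$, let $\Theta_r=\{\theta\in\mathbb R/\mathbb Z:\Delta(\theta)\le r\}$ and $j=\lceil\sqrt n/r\rceil$. Since $y$ is primitive, $\Delta(1/2)\ge2\sqrt n>jr$. So the $j$-fold sumset of $\Theta_r$ is a proper compact subset of the circle. The Raikov–Kneser inequality $|A+B|\ge\min(1,|A|+|B|)$, for nonempty compact subsets of the circle, yields $|\Theta_r|\le r/\sqrt n$. This bound is trivial for $r\ge\sqrt n$. Therefore
$$\mathbb P(\langle X,y\rangle=h)\le2\cdot7^{-n}+\frac C{\sqrt n}\int_0^\infty e^{-c(\sqrt n\,r)^{1/2}}\,dr\le\frac{C_1}n,\tag{12}$$
where $C_1\ge1$ is absolute.

### Step 5. The polytope

Take $M=n^3$ independent copies $(P_j,X_j,R_j)$. Let $\mathcal B$ be the set of $b\in(n^{-1}\mathbb Z)^M$ with $\eta\le\|b\|_\infty\le1/2$ and at most $\delta^{-2}$ nonzero coordinates. Its size is polynomial in $n$. With probability tending to $1$, the following all hold.

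1. The points $0,\pm X_j$ are distinct, $|R_j|\le\sqrt n$, and $|\langle R_i,R_j\rangle|\le\delta^2n$ for $i\ne j$.
2. $\operatorname{dist}(v+\sum b_jR_j,\Lambda)>4\delta\sqrt n$ for all $v\in\mathcal N$ and $b\in\mathcal B$.
3. Every affine hyperplane contains at most $n+6C_1n^2$ of the $X_j$.

Property 1 follows from (10) and the bound on atoms.

For property 2, condition on all samples except one with $|b_j|\ge\eta$, and apply (11). Then take a union bound, using $|\mathcal N|(2/3)^n\le(5/6)^n$.

For property 3, the samples in a hyperplane lie in the affine hull of at most $n$ of them. There are at most $M^n$ choices of these indices. By (12) and Chernoff's bound, each resulting hull contains more than $6C_1n^2$ further samples with probability at most $2^{-n^2}$.

Fix such samples and let $K=\operatorname{conv}(\pm X_1,\dots,\pm X_M)$. It is full-dimensional by property 3. We show that its only lattice points are $0$ and the $\pm X_j$.

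Any lattice point of $K$ has the form $\sum\alpha_jX_j$ with $\|\alpha\|_1\le1$. At most one coefficient has $|\alpha_j|>1/2$. If there is one, subtract $\operatorname{sign}(\alpha_j)X_j$. We obtain
$$z=\sum b_jX_j\in\Lambda,\qquad\|b\|_1\le1,\quad\|b\|_\infty\le\tfrac12,$$
and it suffices to show that $z=0$. Note that $\sum b_jP_j\in Q$. By property 1, whenever $\|\beta\|_1\le1$,
$$\Big|\sum\beta_jR_j\Big|^2\le(\|\beta\|_\infty+\delta^2)\,n.\tag{13}$$

Suppose $\|b\|_\infty>2\eta$. Replace the coordinates with $|b_j|\le\delta^2$ by zero, and round the others toward zero to multiples of $1/n$. For large $n$ this gives $b'\in\mathcal B$ with $\|b-b'\|_\infty\le\delta^2$ and $\|b-b'\|_1\le1$. By (13), $z$ is within $(1+\sqrt2)\delta\sqrt n$ of $v+\sum b_j'R_j$ for some $v\in\mathcal N$. This contradicts property 2.

Hence $\|b\|_\infty\le2\eta$. Then (13) gives $\operatorname{dist}(z,Q)\le\sqrt{3\eta n}<a\sqrt n/100$, and (6) forces $z=0$.

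So $K$ has exactly $2n^3+1$ lattice points, and by property 3 every affine hyperplane contains at most $Cn^2$ of them. Since $(2n^3+1)^{1/n}\to1$, we get $s_n\ge cn$ for large $n$. Decreasing $c$ covers the remaining dimensions. $\blacksquare$

## References

1. M. Alexander, M. Henk, A. Zvavitch, *A discrete version of Koldobsky's slicing inequality*, arXiv:1511.02702.
2. M. Beck, S. Everett, *Lonely runner relations*, arXiv:2609.06259.
3. K. Bezdek, A. E. Litvak, *Covering convex bodies by cylinders and lattice points by flats*, J. Geom. Anal. 19 (2009).
4. M. Fradelizi, *Sections of convex bodies through their centroid*, Arch. Math. 69 (1997).
5. A. Freyer, M. Henk, *Bounds on the lattice point enumerator via slices and projections*, Discrete Comput. Geom. 67 (2022).
6. A. Freyer, M. Henk, *Polynomial bounds in Koldobsky's discrete slicing problem*, arXiv:2303.15976.
7. R. Kannan, L. Lovász, M. Simonovits, *Isoperimetric problems for convex bodies and a localization lemma*, Discrete Comput. Geom. 13 (1995).
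8. B. Klartag, J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025).
9. H. Kober, *On the arithmetic and geometric means and on Hölder's inequality*, Proc. Amer. Math. Soc. 9 (1958).
10. G. Kuperberg, *From the Mahler conjecture to Gauss linking integrals*, Geom. Funct. Anal. 18 (2008).
11. B. Letwin, V. Reis, T. Rothvoss, *Strongly log-concave measures and lattices*, arXiv:2610.29238.
12. J. Milnor, D. Husemoller, *Symmetric Bilinear Forms*, Springer, 1973.
13. OpenAI, *The symmetric Mahler conjecture and its equality cases*, preprint, September 2026, github.com/openai/math.
14. O. Regev, *A note on Koldobsky's lattice slicing inequality*, arXiv:1608.04945.
15. B. S. Kashin, *Diameters of some finite-dimensional sets and classes of smooth functions*, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).
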